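\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathscr B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\esup}{\operatorname*{ess\,sup}}
\newcommand{\jk}{\langle k\rangle}

\begin{document}
\title{Existence, Uniqueness and Lift of Steady Viscous Flow\\
past a Body in an Unbounded Shear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove existence and local uniqueness, for small data, of steady
Navier--Stokes flow past a Lipschitz body when the velocity at infinity is a
simple shear, $\xi+Sx_2e_1$, both in space and in the plane. We also expand the
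force on the body, with explicit error bounds. In particular, we prove
Saffman's law for the lift on a sphere, its extensions by Harper and Chang and
by Asmolov and McLaughlin, and the existence of the lift on a cylinder
predicted by Bretherton. In space, if $\xi$ is parallel to $e_1$ and the lift
is not zero, the disturbance has an infinite Dirichlet integral.
\end{abstract}

\section*{Introduction}
A rigid body $\B$ is held in a viscous liquid that occupies its exterior,
$\Omega\subset\R^d$, $d=2,3$. Far from $\B$, the liquid is in simple shear. One
would like to know whether a steady flow exists and, if so, what force it
exerts on $\B$. In dimensionless variables, velocity and pressure must satisfy
\begin{equation}\label{NS}
\begin{gathered}
v\cdot\nabla v=\Delta v-\nabla p,\qquad \Div v=0\qquad\text{in }\Omega,\\
v=\omega\times x\ \text{ at }\partial\Omega,\qquad
\lim_{|x|\to\infty}(v-V)=0,\qquad V:=\xi+Sx_2e_1 .
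\end{gathered}
\end{equation}
Here $S>0$ is the shear Reynolds number, and $\xi$ is the velocity of the
undisturbed liquid at the origin. The vector $\omega$ allows a body of
revolution to spin about its axis, although we shall not need any relation
between $\omega$ and the shape of $\B$. The force is
\begin{equation}\label{force}
F:=\int_{|x|=R}\big(\nabla v+\nabla v^{\top}-pI-v\otimes v\big)\frac{x}{|x|},
\qquad R\text{ large}.
\end{equation}
It does not depend on $R$, and it is the resultant of the stress on
$\partial\Omega$ when $\omega\times x$ is tangential.

Problem \eqref{NS} has a long history. For the unit ball, $\xi=Ue_1$ and
$|U|\ll\sqrt S\ll1$, Saffman \cite{Sa} found the lift
\begin{equation}\label{Saff}
F_2\simeq 6.46\,U\sqrt S,
\end{equation}
which has become a basic formula in the mechanics of suspensions. Harper and
Chang \cite{HC} treated bodies of arbitrary shape, and Asmolov \cite{As} and
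McLaughlin \cite{McL} allowed $U$ to be comparable with $\sqrt S$. The circular
cylinder had been studied earlier by Bretherton \cite{Br}. We refer to
\cite{St,CMM} for later developments. These works rely on formal asymptotic
expansions, and they take the existence of the flow for granted.

The rigorous theory concerns other conditions at infinity. For $S=0$, existence
in space goes back to Leray \cite{Le}, existence in the plane for small
$\xi\ne0$ is due to Finn and Smith \cite{FS}, and low Reynolds number
expansions are justified in \cite{FHW}. The case in which $V$ is a rigid motion
is treated in \cite[Chapter XI]{Gab}. For more general linear fields $V$ there
are results on the initial-value problem \cite{HS,CGH}. For steady flow near a
shear there are a Liouville theorem in the whole plane \cite{Wa} and
perturbation results in a channel \cite{GGKRS}. To our knowledge, however, no
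existence theorem for \eqref{NS} with $S>0$ is available, even for a ball and
arbitrarily small data, and \eqref{Saff} has not been proved.

The difficulty is easy to locate. The equation for the disturbance $u=v-V$
contains the unbounded drift $Sx_2\partial_1u$ and the term $Su_2e_1$. The
latter contributes $S\int u_1u_2$ to the energy balance. In an exterior domain
this quantity is not controlled by the Dirichlet integral, however small $S$
may be.

The purpose of this paper is to solve \eqref{NS} for small data and to compute
$F$. In space we prove existence and local uniqueness whenever
$|\xi|+S+|\omega|$ is small, with no condition on the ratios of these
parameters; see Theorem \ref{th:ex}. We then expand the force on an arbitrary
body; see Theorem \ref{th:force}. For the unit ball and $|\omega|\le\sqrt S$
the result reads
\[
F_2=\frac9\pi\,U\sqrt S\,J_3\Big(\frac U{\sqrt S}\Big)
+O\Big(|U|\big(|\omega|+\eta^2\log^2\eta\big)\Big),\qquad \eta=|U|+\sqrt S,
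\]
where $J_3$ is an explicit continuous function with $J_3(0)>0$. We also show
that, for $\xi=Ue_1$, a non-zero lift forces $\nabla u\notin L^2(\Omega)$; see
Theorem \ref{th:D}. Thus Saffman's flow lies outside Leray's class. The plane
problem is solved in Theorem \ref{th:2d}.

Our starting point is the method by which Galdi \cite{Ga} obtains the spatial
decay of time-periodic flow around a spinning body. He passes to the whole
space at the price of a force with bounded support. He then regards the flow as
the solution of a Cauchy problem, in a frame where the unbounded drift
disappears, and lets time tend to infinity so that the initial datum is
forgotten. We apply this idea to a steady flow, in the frame carried by the
shear. Unlike a rotation, this change of frame is not an isometry, and the term
$Su_2e_1$ produces algebraic growth in time (the lift-up effect \cite{EP}). As
a result, the linear solution operator loses four powers of the frequency near
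the origin, instead of two. The main point of our proof is that this loss
affects the components of $u$ unequally, and in such a way that the nonlinear
term can still be estimated, uniformly in $S$ when $d=3$; see Lemmas
\ref{lem:T} and \ref{lem:bil}.

Several other tools are borrowed. The Cauchy problem is solved by Kelvin's
sheared waves \cite{Ke}, written in the usual Orr--Sommerfeld and Squire
variables. Our norms are anisotropic versions of the pseudomeasure norms of
\cite{LS,CK}, adapted to the wakes of width $|x_1|^{1/3}$ known from the formal
theory \cite{Br,AF}. The body is replaced by a force supported in $\B$, as in
the method of induced forces \cite{MBB}. In the plane we exploit a logarithmic
gain of the kind used in \cite{FS}.

Two questions are left for future work. Our uniqueness holds in a ball of a
suitable space, and we do not know whether large solutions can coexist with the
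small one. Nor do we know whether \eqref{NS} is solvable for large data.
Theorem \ref{th:D} indicates that this would require an a priori bound other
than Leray's.

The paper is organized as follows. Section 1 contains notation and known
results. In Section 2 we solve the linear problem, and in Section 3 the
nonlinear one in space. Section 4 is devoted to the force, and Section 5 to the
plane case.

\section{Preliminaries}
The body $\B$ is the closure of a bounded Lipschitz domain $\Omega_0$, and
$\Omega=\R^d\setminus\B$ is connected. Plane vectors are regarded as space
vectors with zero third component, and $\omega$ is parallel to $e_3$ when
$d=2$. We write $\|\cdot\|_r$ for the norm of $L^r$, and $H^s$ for the Sobolev
spaces based on $L^2$. Unless otherwise stated, the positive constants $C$, $c$
and those implied by $O(\cdot)$ depend at most on $\B$. We set
\[
\eta:=|\xi|+\sqrt S,\qquad \delta:=|\xi|+S+|\omega|,
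\]
and always assume $S>0$ and $\eta\le1/2$. The data in the theorems of Sections
3--5 are real. For one step in Section 4, however, we allow in all estimates
complex-valued fields and
\begin{equation}\label{cx}
\xi_1\in\mathbb C,\quad |\operatorname{Im}\xi_1|\le2\sqrt S,\qquad
\xi_2,\xi_3\in\R .
\end{equation}

Let $\hat u(k)=\int e^{-ik\cdot x}u(x)\,dx$. We split $u=u^\flat+u^\sharp$,
where the transforms of $u^\flat$ and $u^\sharp$ are the restrictions of
$\hat u$ to $|k|\le1$ and to $|k|>1$. We put $\jk=1+|k|$,
$P(k)=I-k\otimes k/|k|^2$, and
\[
\kappa=(k_1^2+k_3^2)^{1/2},\qquad \rho=|k|+(S|k_1|)^{1/3},\qquad
\sigma=\frac1{\rho|k|},\qquad \varpi(r)=\frac1{r^2}+\frac S{r^4}.
\]
The function $\rho$ is even and subadditive, and
\begin{equation}\label{rho}
|k|\le\rho\le2\max\{|k|,\sqrt S\},\qquad |k_1|\,\varpi(\rho)\le 2/\rho .
\end{equation}
Our main weight is $w:=\varpi(\rho)$ if $d=3$, and $w:=\sigma$ if $d=2$.

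The set $\Sigma_r=\{\rho\le r\}$ lies in the box $|k_1|\le\min\{r,r^3/S\}$,
$|k_2|,|k_3|\le r$. We call $\Sigma_R\setminus\Sigma_{R/2}$ the \emph{shell} of
radius $R$, and sums over $R$ are always dyadic. Note that
$4\le\varpi(R/2)/\varpi(R)\le16$. For $d=3$ we obtain
\begin{equation}\label{vol}
|\Sigma_r|\le\frac{Cr}{\varpi(r)},\qquad
\sup_{l}\int_{\Sigma_r}\frac{dk}{|k-l|}\le\frac C{\varpi(r)},\qquad
\int_{\Sigma_r}w\le Cr .
\end{equation}
The second inequality follows by integrating first in $(k_2,k_3)$, and the
third by summing the first over shells.

For a vector $a$, let $[a]:=\kappa^{-1}|k_1||a_1|+|a_2|+|a_3|$. This expression
does not depend on $k_2$. Among the tempered vector fields whose transforms are
locally integrable, we define the Banach space $X$ of solenoidal fields $u$,
and the Banach space $Y$ of fields $f$, by the norms
\begin{align*}
\|u\|_X&:=\esup_k\frac1\jk\Big(\frac{|\hat u|}{w}+\frac{|\hat u_2|}{\sigma}\Big)
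+\|u^\sharp\|_{H^1},\\
\|f\|_Y&:=\esup_k\frac1\jk\Big([\hat f]+\frac{\rho^2}{S+\rho^2}|\hat f|\Big)
+\|f^\sharp\|_{H^{-1}} .
\end{align*}
We also use the weaker norm
$\|u\|_Z:=\|\widehat{u^\flat}\|_1+\|u^\sharp\|_{H^1}$. Let $\cW$ be the space
of solenoidal fields in $H^1(\Omega_0)$, and let $\cR$ denote restriction to
$\Omega_0$. By \eqref{vol},
\begin{equation}\label{XZ}
\|\cR u\|_\cW\le C\|u\|_Z\le C\|u\|_X\qquad(d=3).
\end{equation}
Finally, $\cM$ is the space of $\mu\in H^{-1}(\R^d)$ with support in $\B$.
Testing $\mu$ and $x_j\mu$ with $e^{-ik\cdot x}$ times a fixed cut-off
function, we get
\begin{equation}\label{mu}
\sup_k\jk^{-1}\big(|\hat\mu|+|\nabla\hat\mu|\big)
+\|\jk^{-1}\nabla\hat\mu\|_2+\|\mu\|_Y\le C\|\mu\|_\cM .
\end{equation}

The next two lemmas are classical. For the first see
\cite[Chapters III and IX]{Gab}, and for the second \cite[Section V.2]{Gab}.

\begin{lemma}\label{lem:cl}
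Let $D\subset\R^d$, $d=2,3$, be a bounded Lipschitz domain.
{\rm(i)} A distribution whose gradient is in $H^{-1}(D)$ belongs to $L^2(D)$.
{\rm(ii)} A function in $C_0^\infty(D)$ with zero mean is the divergence of a
field in $C_0^\infty(D)$.
{\rm(iii)} A solution $v\in H^1(D)$ of the differential equations in
\eqref{NS} is smooth in $D$, together with its pressure.
\end{lemma}

\begin{lemma}\label{lem:St}
For every $b\in\cW$, the problem $\Delta\mathsf h=\nabla\phi$,
$\Div\mathsf h=0$ in $\Omega$, $\mathsf h=b$ at $\partial\Omega$, has exactly
one solution with $\nabla\mathsf h,\phi\in L^2(\Omega)$ and, if $d=3$,
$\mathsf h\in L^6(\Omega)$. Moreover,
$\|\nabla\mathsf h\|_2+\|\phi\|_2\le C\|b\|_\cW$.
\end{lemma}

We extend $(\mathsf h,\phi)$ by $(b,0)$ in $\Omega_0$ and set
$\Lambda b:=-\Delta\mathsf h+\nabla\phi$. Then $\Lambda:\cW\to\cM$ is bounded.
Let $\Gamma_0:=P/|k|^2$. If $d=3$ and $\mu\in\cM$, we define $T_0\mu$ by
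$\widehat{T_0\mu}=\Gamma_0\hat\mu$. Clearly $T_0\Lambda b=\mathsf h$. Also,
$T_0\mu$ is a Stokes flow in $\Omega$ in the class of Lemma \ref{lem:St}, so it
coincides with the field $\mathsf h$ associated with $\cR T_0\mu$. Therefore
\begin{equation}\label{Lam}
\cR T_0\Lambda=I,\qquad
P\hat\mu=P\widehat{\Lambda\beta}\quad\text{for }\beta=\cR T_0\mu\qquad(d=3).
\end{equation}
We put $\ell(b):=\widehat{\Lambda b}(0)$, so that $-\ell(b)$ is the force that
the Stokes flow $\mathsf h$ exerts on $\B$. The restriction of $\ell$ to
constant vectors is the resistance matrix $K$. For the unit ball, $K=6\pi I$.

\section{Linear Problem}
In this section we study the system
\begin{equation}\label{lin}
V\cdot\nabla u+Su_2e_1-\Delta u+\nabla\mathsf p=f,\qquad \Div u=0,
\end{equation}
first in $\R^d$ and then in $\Omega$. Let
\[
\cL:=-Sk_1\partial_{k_2}+|k|^2+i\xi\cdot k,\qquad
q:=|k|^2\hat u_2,\qquad \zeta:=k_3\hat u_1-k_1\hat u_3 .
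\]
A solenoidal field $u$ solves \eqref{lin} in $\R^d$, for some $\mathsf p$, if
and only if
\begin{equation}\label{curl}
k\times\big(\cL\hat u+S\hat u_2e_1-\hat f\big)=0 .
\end{equation}
Take the scalar product of the bracket with $|k|^2e_2-k_2k$ and with
$k_3e_1-k_1e_3$. These vectors span $k^\perp$ when $\kappa\ne0$. Since
$k\cdot\cL\hat u=Sk_1\hat u_2$, we find
\begin{equation}\label{qz}
\cL q=\kappa^2\hat f_2-k_2(k_1\hat f_1+k_3\hat f_3),\qquad
\cL\zeta=k_3\hat f_1-k_1\hat f_3-\frac{Sk_3}{|k|^2}\,q .
\end{equation}
In Fourier variables, passing to the frame carried by the shear means following
the lines $k_t:=k+Stk_1e_2$. Indeed, for locally integrable $\varphi$ and $g$,
the equation $\cL\varphi=g$ gives, for each $t>0$ and a.a.\ $k$,
\begin{equation}\label{duh}
\varphi(k)=E(t,k)\varphi(k_t)+\int_0^tE(s,k)g(k_s)\,ds,
\end{equation}
where
\[
E(t,k):=e^{-A-it\xi\cdot k_{t/2}},\qquad
A:=\int_0^t|k_s|^2ds=t|k_{t/2}|^2+\frac{S^2t^3k_1^2}{12}.
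\]
This is Duhamel's formula for the Cauchy problem whose initial datum is the
steady solution itself. Letting $t\to\infty$ for both equations \eqref{qz}, and
using $E(s,k)E(t,k_s)=E(s+t,k)$, we are led to define
\begin{equation}\label{T}
\widehat{Tf}(k):=\int_0^\infty E(t,k)N(t,k)\hat f(k_t)\,dt .
\end{equation}
Here the matrix $N$ is given by
\begin{gather*}
Na:=\frac{\zeta_a}{\kappa^2}(k_3e_1-k_1e_3)
+\frac{q_a}{\kappa^2|k|^2}(|k|^2e_2-k_2k),\\
q_a:=\kappa^2a_2-(k_2+Stk_1)(k_1a_1+k_3a_3),\qquad
\zeta_a:=k_3a_1-k_1a_3-k_3q_a\Theta,\qquad
\Theta:=\int_0^t\frac{S\,ds}{|k_s|^2}.
\end{gather*}
Observe that $N$ is even in $k$, that $N(0,k)=P(k)$, and that $N(t,k)k_t=0$. In
particular, $Tf$ depends only on $P\hat f$.

We write $\cE:=\exp\big(-ct(\rho(k)^2+\rho(k_t)^2)\big)$, where $c$ may
decrease from one occurrence to the next.

\begin{lemma}\label{lem:EN}
We have $|E|\le C\cE$ and
\begin{equation}\label{N}
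|Na|\le C\big(|a|+St[a]\big),\qquad |(Na)_2|\le\frac{|k_t|}{|k|}[a],\qquad
|N-P(k)|\le CSt .
\end{equation}
If $d=2$, the second bound holds for $|Na|$. Moreover, for $g\ge0$,
\begin{equation}\label{schur}
\Big\|\int_0^\infty\cE\,|k||k_t|\,g(k_t)\,dt\Big\|_2\le C\|g\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The expression for $A$ shows that
\begin{equation}\label{A}
t(|k|^2+|k_t|^2)\le6A,\qquad t(S|k_1|)^{2/3}\le(12A)^{1/3},\qquad
t\sqrt S|k_1|\le2\sqrt A .
\end{equation}
By \eqref{cx} we deduce $|E|\le e^{-A+4\sqrt A}\le C\cE$.

If $St|k_1|\le|k_t|/2$, then $|k_s|^2\ge\kappa|k_t|/2$ for $0\le s\le t$.
Otherwise we use $\Theta\le\pi/(|k_1|\kappa)$, which follows by integrating
over all $s\in\R$. In both cases $\Theta\le2\pi St/(\kappa|k_t|)$. Since
$|q_a|\le\kappa|k_t|[a]$, we get $|k_3q_a\Theta|\le2\pi St\kappa[a]$. Now
\[
(Na)_2=\frac{q_a}{|k|^2},\qquad
|Na|^2=\frac{|\zeta_a|^2}{\kappa^2}+\frac{|q_a|^2}{\kappa^2|k|^2},\qquad
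|k_t|\le(1+St)|k| .
\end{equation*}
```

That last display was closed incorrectly; the source continues below from the start of that display, which replaces it.

```latex
\[
(Na)_2=\frac{q_a}{|k|^2},\qquad
|Na|^2=\frac{|\zeta_a|^2}{\kappa^2}+\frac{|q_a|^2}{\kappa^2|k|^2},\qquad
|k_t|\le(1+St)|k| .
\]
This gives the first two bounds in \eqref{N}, and also the claim for $d=2$,
where $\zeta_a=0$. The third bound follows in the same way, because $q_a$
differs from its value at $t=0$ by at most $St\kappa^2|a|$.

By the Schwarz inequality, the square of the integral in \eqref{schur} is at
most $C\int_0^\infty|k_t|^2e^{-ct|k_t|^2}g(k_t)^2dt$. We integrate in $k$, use
that $k\mapsto k_t$ preserves measure, and then integrate in $t$.
\end{proof}

We shall often absorb factors into $\cE$. This is possible for powers of
$t\rho(k)^2$ and $t\rho(k_t)^2$. Since
\[
|\rho(k_t)-\rho(k)|\le St|k_1|\le t\min\{\rho(k),\rho(k_t)\}^3,
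\]
it is also possible for $\rho(k)/\rho(k_t)$, for its reciprocal, and for
$\langle k_t\rangle/\jk$. When $|k|\ge\sqrt S$ we may absorb $St$ and
$|k|/|k_t|\le1+St$ as well.

\begin{lemma}\label{lem:T}
Let $d=2,3$ and $f\in Y$. Then $Tf$ is the only solution in $X$ of \eqref{lin}
in $\R^d$, and
\begin{equation}\label{Test}
\|Tf\|_X\le C\|f\|_Y,\qquad
\|(Tf)^\sharp\|_{H^{s+1}}\le C\big(\|f\|_Y+\|f^\sharp\|_{H^{s-1}}\big),
\quad 0\le s\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\|f\|_Y=1$ and $u=Tf$. By Lemma \ref{lem:EN},
\begin{align*}
|\hat u|&\le C\int_0^\infty\cE\,\langle k_t\rangle
\Big(1+\frac S{\rho(k_t)^2}+St\Big)dt\le C\jk\varpi(\rho),\\
|\hat u_2|&\le\frac C{|k|}\int_0^\infty\cE\,\langle k_t\rangle|k_t|\,dt
\le C\jk\sigma .
\end{align*}
If $d=2$, the second line applies to $|\hat u|$. For $|k|>1$ we absorb $St$ and
powers of $|k|/|k_t|\ge1/|k_t|$, and obtain
\[
|k|^{s+1}|\hat u(k)|\le C\int_0^\infty\cE\,|k||k_t|\,g(k_t)\,dt,\qquad
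g:=|k|^{s-1}\min\{1,|k|\}^3|\hat f| .
\]
On $|k|\le1$ we have $g\le2|k|^2(1+S/\rho^2)\le4$. Thus \eqref{Test} follows
from \eqref{schur}.

By construction, $k\cdot\hat u=0$. On almost every line parallel to $e_2$, the
function $\hat u$ is locally absolutely continuous and satisfies \eqref{qz},
hence \eqref{curl}. The latter equation expresses
$\partial_{k_2}(k_1\,k\times\hat u)$ as a locally integrable function on
$\R^d$. It therefore holds in the sense of distributions, and $u$ solves
\eqref{lin}.

Finally, let $u\in X$ solve \eqref{lin} with $f=0$. By \eqref{duh},
$q(k)=E(n,k)q(k_n)$ for all $n\in\mathbb N$ and a.a.\ $k$. If $\kappa\ne0$, the
first factor decays exponentially in $n$, while the second grows at most
polynomially. Hence $q=0$. The same argument then gives $\zeta=0$, so that
$u=0$.
\end{proof}

We next compare $T$ with the Stokes operator $T_0$ on the body. Set
\[
\Gamma(k):=\int_0^\infty EN\,dt,\qquad
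\Gamma_1(k):=-\frac{i\xi\cdot k}{|k|^4}P(k).
\]

\begin{lemma}\label{lem:G}
Let $d=2,3$. Then $|\Gamma|\le Cw$, and
\begin{equation}\label{Gexp}
|\Gamma-\Gamma_0-\Gamma_1|\le C\eta^2|k|^{-4}\qquad\text{for }|k|\ge\eta .
\end{equation}
If $\|\mu\|_\cM\le1$ and $\hat y:=\widehat{T\mu}-\Gamma\hat\mu$, then
$\|y\|_Z\le CS|\log S|$ for $d=3$, and $\|y\|_Z\le C\sqrt S$ for $d=2$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem:EN}. Let $\tau=t|k|^2$ and
$\epsilon=\eta/|k|\le1$. Then $|t\xi\cdot k|\le\epsilon\tau$,
$|N-P|\le C\epsilon^2\tau$, and
\[
A+it\xi\cdot k_{t/2}=\tau+it\xi\cdot k+O\big(\epsilon^2(\tau^2+\tau^3)\big).
\]
Taylor's formula and the bound $|E|\le Ce^{-c\tau}$ give
$|EN-e^{-\tau}(1-it\xi\cdot k)P|\le C\epsilon^2e^{-c\tau}$. Integration in $t$
yields \eqref{Gexp}.

Next, $|\hat\mu(k_t)-\hat\mu(k)|\le S|k_1|\int_0^t|\nabla\hat\mu(k_s)|\,ds$.
For $s\le t$ we have $\rho(k_s)\le\max\{\rho(k),\rho(k_t)\}$, and so
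$|E(t,k)|\le Ce^{-ct\rho(k)^2}\cE(s,k)$. Integrating first in $t$ and using
\eqref{rho}, we find
\[
|\hat y(k)|\le CS|k_1|\varpi(\rho)\int_0^\infty\cE(s,k)|\nabla\hat\mu(k_s)|\,ds
\le\frac{CS}{\rho}\int_0^\infty\cE(s,k)|\nabla\hat\mu(k_s)|\,ds .
\]
By \eqref{mu}, and \eqref{schur} with $g=\jk^{-1}|\nabla\hat\mu|$, we get
$\|y^\sharp\|_{H^1}\le CS$. On $|k|\le1$ we get $|\hat y|\le CS\rho^{-3}$. The
integral of $\rho^{-3}$ over the shell of radius $R$ is at most
$CR^{d-1}/(R^2+S)$. Summing over $R\le2$ completes the proof.
\end{proof}

Let now $d=3$. Since $\Gamma_1$ is odd, \eqref{Gexp} and \eqref{vol} show that
the matrix
\begin{equation}\label{M}
M=M(\xi,S):=\frac1{(2\pi)^3}\lim_{R\to\infty}\int_{|k|<R}(\Gamma_0-\Gamma)\,dk
\end{equation}
is well defined, and that $|M|\le C\eta$.

\begin{lemma}\label{lem:exp}
Let $d=3$. There is an operator $D_\xi:\cM\to\cW$, linear in $\xi$ and of norm
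at most $C|\xi|$, such that
\[
\|\cR T\mu-\cR T_0\mu+M\hat\mu(0)-D_\xi\mu\|_\cW
\le C\eta^2|\log\eta|\,\|\mu\|_\cM .
\]
\end{lemma}

\begin{proof}
Let $\|\mu\|_\cM=1$ and $m(x,k):=e^{ik\cdot x}\hat\mu(k)-\hat\mu(0)$. By
\eqref{mu}, $|m|+|\nabla_xm|\le C|k|$ for $x\in\B$ and $|k|\le1$. Define
\[
(2\pi)^3D_\xi\mu:=\int_{|k|\le1}\Gamma_1m\,dk
+\int_{|k|>1}e^{ik\cdot x}\Gamma_1\hat\mu\,dk,
\]
where integrals over $|k|>1$ are understood in the $L^2$ sense. This operator
has the stated norm. With $\Gamma_2:=\Gamma-\Gamma_0-\Gamma_1$, we have in
$\Omega_0$
\[
(2\pi)^3(T\mu-T_0\mu-D_\xi\mu-y)
=\int_{|k|\le1}(\Gamma-\Gamma_0)\hat\mu(0)\,dk
+\int_{|k|\le1}\Gamma_2m\,dk+\int_{|k|>1}e^{ik\cdot x}\Gamma_2\hat\mu\,dk .
\]
By \eqref{Gexp}, the first term equals $-(2\pi)^3M\hat\mu(0)+O(\eta^2)$, and
the third is $O(\eta^2)$ in $H^1$. The second is bounded in $C^1(\B)$ by
\[
C\int_{|k|\le\eta}\big(w+|k|^{-2}+\eta|k|^{-3}\big)|k|\,dk
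+C\eta^2\int_{\eta<|k|\le1}\frac{dk}{|k|^3}\le C\eta^2|\log\eta| .
\]
The term $y$ is estimated by Lemma \ref{lem:G}, since
$S|\log S|\le2\eta^2|\log\eta|$.
\end{proof}

We can now solve the exterior problem.

\begin{theorem}\label{th:lin}
Let $d=3$. There is $\eta_0=\eta_0(\B)>0$ with the following property. If
$\eta\le\eta_0$, $f\in Y$ and $b\in\cW$, then exactly one $u\in X$ satisfies
$\cR u=b$ and solves \eqref{lin} in $\Omega$ for some $\mathsf p$. It is given
by
\begin{equation}\label{rep}
u=T(\Lambda\beta+f),\qquad \beta=(\cR T\Lambda)^{-1}(b-\cR Tf),
\end{equation}
and $\|u\|_X+\|\beta\|_\cW\le C(\|b\|_\cW+\|f\|_Y)$.
\end{theorem}

\begin{proof}
By \eqref{Lam} and Lemma \ref{lem:exp}, $\cR T\Lambda=I+O(\eta)$ on $\cW$. For
small $\eta$ this operator has an inverse of norm at most 2. Since
$\Lambda\beta$ vanishes in $\Omega$, formula \eqref{rep} defines a solution.
The estimate follows from \eqref{XZ}, \eqref{mu} and \eqref{Test}.

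Let $u\in X$ be a solution with $f=0$ and $b=0$. By Lemma \ref{lem:cl}(i),
$\mathsf p$ is square integrable on bounded subsets of $\Omega$. After we
extend it by zero, the left-hand side of the first equation in \eqref{lin} is
an element $\mu$ of $\cM$. Lemma \ref{lem:T} and \eqref{Lam} give
$u=T\mu=T\Lambda\beta$ for some $\beta\in\cW$. Then $\cR T\Lambda\beta=0$, so
that $\beta=0$ and $u=0$.
\end{proof}

\section{On the Solvability of the Nonlinear Problem}
In this section and the next, $d=3$. The norm of $X$ contains no separate
condition on $u_3$, but incompressibility provides one. Indeed,
$|k_3\hat u_3|\le|k_1\hat u_1|+|k||\hat u_2|$, and so \eqref{rho} gives
\begin{equation}\label{z}
|\hat u_2|+|\hat u_3|\le Cz\,\|u\|_X\quad\text{for }|k|\le1,\qquad
z:=\min\Big\{w,\frac1{\rho|k_3|}\Big\}.
\end{equation}

\begin{lemma}\label{lem:conv}
We have $w\in L^s_{\rm loc}$ for $1\le s<5/4$, and $z\in L^s_{\rm loc}$ for
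$1\le s<7/4$. Furthermore,
\begin{equation}\label{conv}
w*w\le C\rho w,\qquad |k|\,(w*\sigma)\le C,\qquad |k_3|\,(z*z)\le C .
\end{equation}
\end{lemma}

\begin{proof}
The substitution $k\mapsto\sqrt Sk$ reduces all statements to the case $S=1$.
On the shell of radius $R\le1$, the integral of $w^s$ is at most $CR^{5-4s}$.
For $s>1$, that of $z^s$ is at most
\[
CR^4\int_\R\min\{R^{-4},(R|k_3|)^{-1}\}^s\,dk_3=C_sR^{7-4s}.
\]
This proves the summability properties. Now fix $k$ and put $r=\rho(k)$.

In $\int w(l)w(k-l)\,dl$ it suffices, by symmetry, to consider the region
$\rho(l)\le\rho(k-l)$. There $\rho(k-l)\ge\max\{r/2,\rho(l)\}$, and \eqref{vol}
yields
\[
(w*w)(k)\le C\varpi(r)\int_{\Sigma_r}w+C\sum_{R\ge r}R\,\varpi(R)
\le Cr\varpi(r).
\]

We split $\int w(l)\sigma(k-l)\,dl$ into two parts. If $\rho(l)\le r/2$, then
$\rho(k-l)\ge r/2$, and hence
\[
|k|\,\sigma(k-l)\le\frac2r\Big(1+\frac{\rho(l)}{|k-l|}\Big).
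\]
By \eqref{vol}, this region contributes at most $Cr^{-1}\sum_{R\le r}R\le C$ to
$|k|(w*\sigma)$. If $\rho(l)>r/2$, then $\rho(k-l)\le3\rho(l)$, so that
$w(l)\le C\varpi(\max\{r,\rho(k-l)\})$. The integral of $\sigma$ over the shell
of radius $R$ is at most $C/(R\varpi(R))$. Thus the second region contributes
at most
\[
C|k|\Big(\sum_{R\le r}\frac{\varpi(r)}{R\,\varpi(R)}+\sum_{R>r}\frac1R\Big)
\le C|k|\Big(\sum_{R\le r}\frac R{r^2}+\frac1r\Big)\le C .
\]

Finally, let $z_0$ be the restriction of $z$ to $\Sigma_1$. Outside $\Sigma_1$
we have $z\le w\le2\sigma$, whence $z*z\le4\,w*\sigma+z_0*z_0$. From
$|k_3|\le|l_3|+|k_3-l_3|$ and $|k_3|z_0\le1/\rho$ we obtain
\[
|k_3|\,(z_0*z_0)\le2\|\rho^{-1}\|_{L^4(\Sigma_1)}\|z_0\|_{4/3}<\infty .
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bil}
If $u,u'\in X$, then $\|\Div(u\otimes u')\|_Y\le C\|u\|_X\|u'\|_X$.
\end{lemma}

\begin{proof}
Write $u\otimes u'=G+G'$, with $G:=u^\flat\otimes u'^\flat$. Each term of $G'$
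has a high-frequency factor. Since $H^1\subset L^4$,
\begin{equation}\label{Gp}
\|G'\|_2\le C\|u\|_Z\|u'\|_Z .
\end{equation}
Suppose now that $\|u\|_X=\|u'\|_X=1$. The transforms of $u^\flat,u'^\flat$ are
bounded in $L^1$, and those of $u^\sharp,u'^\sharp$ in $L^2\cap L^\infty$.
Hence $|\widehat{G'}|\le C$. Together with \eqref{Gp}, this gives
$\|\Div G'\|_Y\le C$.

Let $f=\Div G$, that is, $\hat f_j=i\sum_mk_m\hat G_{jm}$. From \eqref{rho},
\eqref{z} and \eqref{conv} we get
\[
|\hat G|\le C\rho w,\qquad |k_1||\hat G|\le C,\qquad
|k|\big(|\hat G_{2j}|+|\hat G_{j2}|\big)\le C,\qquad |k_3||\hat G_{33}|\le C .
\]
Thus all nine terms $k_m\hat G_{jm}$ are bounded, except possibly
$k_3\hat G_{13}$. This term occurs in $\hat f_1$, and
$\kappa^{-1}|k_1||k_3\hat G_{13}|\le|k_1||\hat G|\le C$. Therefore
$[\hat f]\le C$. Moreover, $|\hat f|\le C\rho^2w=C(S+\rho^2)/\rho^2$, and
$\hat f$ vanishes for $|k|>2$. It follows that $\|f\|_Y\le C$.
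\end{proof}

Given a solution $v$ of \eqref{NS}, we always extend its disturbance $u=v-V$ to
$\Omega_0$ by
\begin{equation}\label{b}
b:=\omega\times x-\xi-Sx_2e_1\in\cW .
\end{equation}

\begin{theorem}\label{th:ex}
Let $d=3$. There are $\varepsilon_0,\varepsilon_1>0$, depending only on $\B$,
such that the following holds if $\delta=|\xi|+S+|\omega|\le\varepsilon_0$.
Problem \eqref{NS} has exactly one solution $v=V+u$ with
$\|u\|_X\le\varepsilon_1$, the pressure being determined up to a constant. This
solution is smooth in $\Omega$, satisfies $\|u\|_X\le C\delta$, and attains the
limit in \eqref{NS} uniformly. Moreover, outside a large ball,
\[
u\in L^r\ \text{ for all }r>5,\qquad u_2,u_3\in L^r\ \text{ for all }r>7/3 .
\]
\end{theorem}

\begin{proof}
We have $V\cdot\nabla V=S\xi_2e_1$. Hence, for $u\in X$, the differential
equations and the boundary condition in \eqref{NS} are equivalent to $\cR u=b$
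together with \eqref{lin} in $\Omega$, where
\[
f=-\Div(u\otimes u),\qquad \mathsf p=p+S\xi_2x_1 .
\]
Let $\Psi(u)$ be the solution that Theorem \ref{th:lin} assigns to these data
$f$ and $b$. By Lemma \ref{lem:bil},
\[
\|\Psi(u)\|_X\le C_0(\delta+\|u\|_X^2),\qquad
\|\Psi(u)-\Psi(u')\|_X\le C_0(\|u\|_X+\|u'\|_X)\|u-u'\|_X .
\]
Choose $\varepsilon_1=1/(4C_0)$, and $\varepsilon_0\le\varepsilon_1/(2C_0)$ so
small that $\eta\le\eta_0$. Then $\Psi$ is a contraction of the ball
$\|u\|_X\le\varepsilon_1$, and its fixed point satisfies
$\|u\|_X\le2C_0\delta$. So far, $\xi$ may be as in \eqref{cx}. For real data,
$u$ is real by uniqueness, and it is smooth in $\Omega$ by Lemma
\ref{lem:cl}(iii).

It remains to study $u$ at infinity. Let $\psi$ be a smooth radial function
that vanishes on a ball containing $\B$ in its interior and equals 1 for large
$|x|$. Since $u$ is solenoidal in $\R^3$, Lemma \ref{lem:cl}(ii) provides
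$\chi\in C_0^\infty(\Omega)$ such that $\tilde u:=\psi u+\chi$ is solenoidal.
The field $u-\tilde u$ is in $H^1$ and has bounded support. Its transform is
therefore $O(\jk^{-1})$, and $\tilde u\in X$. The pair
$(\tilde u,\psi\mathsf p)$ is smooth, and it coincides with $(u,\mathsf p)$ for
large $|x|$. By Lemma \ref{lem:T},
\[
\tilde u=T\big(g-\Div(\tilde u\otimes\tilde u)\big)\qquad
\text{for some }g\in C_0^\infty(\R^3).
\]
Split $\tilde u\otimes\tilde u=G+G'$ as in Lemma \ref{lem:bil}. The field
$(\Div G)^\sharp$ belongs to every $H^s$, and $\tilde u^\flat$ is bounded
together with all its derivatives. The product of two $H^1$ functions is in
$W^{1,3/2}\subset H^{1/2}$. Hence $G'\in H^{1/2}$, and \eqref{Test} gives
$\tilde u^\sharp\in H^{3/2}\subset W^{1,3}\cap L^6$. Then $G'\in H^1$, and
\eqref{Test} gives $\tilde u^\sharp\in H^2$. The transform of $\tilde u$ is
thus integrable, and $u\to0$ uniformly by the Riemann--Lebesgue lemma. Finally,
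$\tilde u^\sharp\in L^2\cap L^\infty$, while $\tilde u^\flat$ has the stated
summability by \eqref{z}, Lemma \ref{lem:conv} and the Hausdorff--Young
inequality.
\end{proof}

By \eqref{rep}, the solution satisfies
\begin{equation}\label{fix}
u=T\big(\Lambda\beta-\Div(u\otimes u)\big),\qquad
\cR T\Lambda\beta=b+\cR T\Div(u\otimes u),\qquad \|\beta\|_\cW\le C\delta .
\end{equation}
The first identity says that the divergence in $\R^3$ of the tensor in
\eqref{force} is $-\Lambda\beta$. Consequently,
\begin{equation}\label{Fl}
F=-\widehat{\Lambda\beta}(0)=-\ell(\beta).
\end{equation}

\begin{theorem}\label{th:D}
Let $\xi=Ue_1$, and let $v=V+u$ be the solution of Theorem \ref{th:ex}. If
$(F_2,F_3)\neq(0,0)$, then $\int_\Omega|\nabla u|^2=\infty$.
\end{theorem}

\begin{proof}
In this proof the constants may depend on the data. Let
$f=\Lambda\beta-\Div(u\otimes u)$, $\mathcal O=\{k_1k_3\neq0\}$ and
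$k^\epsilon=(\epsilon^3k_1,\epsilon k_2,\epsilon k_3)$. Put
\[
f^\epsilon(k)=\hat f(k^\epsilon),\qquad q^\epsilon(k)=q(k^\epsilon),\qquad
\zeta^\epsilon(k)=\epsilon^3\zeta(k^\epsilon).
\]
Split $u\otimes u=G+G'$ as before, so that $\widehat{G'}$ is bounded. Let
$j,m\in\{2,3\}$. Since $w\in L^1_{\rm loc}$ and $z\in L^{12/7}_{\rm loc}$,
Young's inequality gives $\hat G_{1j}\in L^{12/7}$ and $\hat G_{jm}\in L^6$.
Also $|\hat G_{11}|\le C\rho w$. Hence, in $L^1_{\rm loc}(\mathcal O)$ as
$\epsilon\to0$,
\[
\hat G_{11}(k^\epsilon)=O(\epsilon^{-3}),\qquad
\hat G_{1j}(k^\epsilon)=O(\epsilon^{-35/12}),\qquad
\hat G_{jm}(k^\epsilon)=O(\epsilon^{-5/6}).
\]
In view of \eqref{Fl}, it follows that $\epsilon^2f_1^\epsilon\to0$ and
$f_j^\epsilon\to-F_j$ in $L^1_{\rm loc}(\mathcal O)$. Set
$a_\epsilon=\epsilon^4k_1^2+k_2^2+k_3^2$ and
$\cL_\epsilon=-Sk_1\partial_{k_2}+a_\epsilon+i\epsilon Uk_1$. Then \eqref{qz}
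becomes
\begin{align*}
\cL_\epsilon q^\epsilon&=(\epsilon^4k_1^2+k_3^2)f_2^\epsilon
-k_2(\epsilon^2k_1f_1^\epsilon+k_3f_3^\epsilon),\\
\cL_\epsilon\zeta^\epsilon&=\epsilon^2k_3f_1^\epsilon
-\epsilon^4k_1f_3^\epsilon-Sk_3q^\epsilon/a_\epsilon .
\end{align*}
Suppose that $\nabla u\in L^2(\Omega)$. Then $\zeta\in L^2(\R^3)$, and
$\|\zeta^\epsilon\|_2=\epsilon^{1/2}\|\zeta\|_2\to0$. The second equation shows
that $q^\epsilon\to0$ in the sense of distributions on $\mathcal O$. The first
then gives $k_3^2F_2-k_2k_3F_3=0$ on $\mathcal O$, that is, $F_2=F_3=0$.
\end{proof}

\section{On the Force Exerted on the Body}
We begin with the matrix $M$. For $d=2,3$ and $\lambda\in\R$, define
\begin{equation}\label{J}
J_d(\lambda):=\frac14\int_0^\infty\!\!\int_{\R^d}
t\,n_1^2\cos(\lambda tn_1)\,e^{-t(|n|^2+h^2/3)}\,
\frac{|n|^2+2n_2^2+h^2}{|n-he_2|^2\,|n+he_2|^2}\,dn\,dt,
\qquad h:=\frac{tn_1}2 .
\end{equation}

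\begin{lemma}\label{lem:M}
{\rm(i)} The matrix \eqref{M} is even in $\xi$. For real $\xi$ we have
$M(\xi,S)=\sqrt S\,M(0,1)+O(|\xi|)$.

{\rm(ii)} Let $d=2,3$. The integral \eqref{J} converges absolutely, $J_d$ is
continuous, and $J_d(0)>0$. If $\xi=Ue_1$ with $U\in\R$, then
\begin{equation}\label{G21}
-\lim_{R\to\infty}\int_{|k|<R}\Gamma_{21}\,dk=2S^{d/2-1}J_d(U/\sqrt S).
\end{equation}
\end{lemma}

\begin{proof}
From the definitions,
\[
\Gamma(k;-\xi,S)=\Gamma(-k;\xi,S),\qquad
\Gamma(k;\xi,S)=S^{-1}\Gamma(k/\sqrt S;\xi/\sqrt S,1).
\]
Hence $M$ is even in $\xi$, $M(0,S)=\sqrt SM(0,1)$, and in integrals of
$\Gamma$ over balls we may replace $E$ by $e^{-A}\cos(t\xi\cdot k_{t/2})$.
Using $1-\cos s\le\min\{2,s^2\}$, Lemma \ref{lem:EN} and \eqref{vol}, we get
\[
|M(\xi,S)-M(0,S)|\le C\int w\min\Big\{1,\frac{|\xi|^2}{\rho^2}\Big\}dk
\le C\sum_RR\min\Big\{1,\frac{|\xi|^2}{R^2}\Big\}\le C|\xi| .
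\]

To prove (ii), we may take $S=1$ and $U=\lambda$. Then
$-\int_{|k|<R}\Gamma_{21}\,dk=\int_0^\infty I_R(t)\,dt$, where
\[
I_R(t):=\int_{|k|<R}e^{-A}\cos(\lambda tk_1)\frac{k_1(k_2+tk_1)}{|k|^2}\,dk .
\]
Over $t\ge1$ and $k\in\R^d$, the integral of the modulus of the integrand is at
most $C\int e^{-c\rho^2}\sigma\,dk<\infty$. For $t\le1$ we subtract from the
integrand the function $e^{-t|k|^2}\cos(\lambda tk_1)k_1k_2/|k|^2$, which is
odd in $k_2$. The difference is bounded by $Cte^{-ct|k|^2}$, and so
$|I_R(t)|\le Ct^{1-d/2}$. By dominated convergence, the left-hand side of
\eqref{G21} equals $\int_0^\infty I_\infty(t)\,dt$.

In $I_\infty$ we substitute $k=n-he_2$. Then $A=t(|n|^2+h^2/3)$ is even in
$n_2$. The remaining factor $n_1(h+n_2)/|n-he_2|^2$ may therefore be replaced
by its even part,
\[
\frac{n_1}2\Big(\frac{h+n_2}{|n-he_2|^2}+\frac{h-n_2}{|n+he_2|^2}\Big)
=\frac{tn_1^2}2\,\frac{|n|^2+2n_2^2+h^2}{|n-he_2|^2\,|n+he_2|^2}.
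\]
This gives \eqref{G21}. For $\lambda=0$ the integrand in \eqref{J} is positive
almost everywhere, and we have just seen that its integral is finite. It
dominates the integrand for every other $\lambda$, which proves the remaining
claims.
\end{proof}

The next lemma will show that, to the accuracy we need, the nonlinear term
contributes to the force only a quadratic form in $\xi$. Let $T_*$ and $E_*$
denote $T$ and $E$ for $\xi=0$ and the same value of $S$.

\begin{lemma}\label{lem:Q}
Let $u'=T\Lambda\xi$ and $u''=T_*\Lambda\xi$. Then
\[
\|\cR T\Div(u'\otimes u')-\cR T_*\Div(u''\otimes u'')\|_\cW
\le C|\xi|^2\eta\log^2\eta .
\]
\end{lemma}

\begin{proof}
We have $|E-E_*|\le|t\xi\cdot k_{t/2}|\max\{|E|,|E_*|\}$, and therefore
$|E-E_*|\le C\min\{1,\eta/\rho(k)\}\cE$. We insert this factor in the estimates
of Lemma \ref{lem:T}. Since
$\sum_{R\le2}R\min\{1,\eta/R\}\le C\eta|\log\eta|$, we obtain
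\begin{equation}\label{TT}
\|(T-T_*)f\|_Z\le C\eta|\log\eta|\,\|f\|_Y .
\end{equation}

We claim that, for $a,a'\in X$,
\begin{equation}\label{ZX}
\|\cR T_*\Div(a\otimes a')\|_\cW
\le C\big(\eta\|a\|_X+|\log\eta|\,\|a\|_Z\big)\|a'\|_X,
\end{equation}
and that the same bound holds for $a'\otimes a$. By \eqref{vol} and Lemmas
\ref{lem:T} and \ref{lem:bil}, the frequencies $|k|\le\eta$ of
$T_*\Div(a\otimes a')$ contribute at most $C\eta\|a\|_X\|a'\|_X$. Split
$a\otimes a'=G+G'$ as in Lemma \ref{lem:bil}. For $|k|>\eta$ we may absorb
$St$, so that
\[
|\widehat{T_*\Div G}(k)|\le C\int_0^\infty\cE\,|k_t||\hat G(k_t)|\,dt,
\]
and likewise for $G'$. By \eqref{schur}, \eqref{Gp} and the Sobolev inequality,
$G'$ contributes at most $C\|a\|_Z\|a'\|_Z$. For $G$ we change variables to
$m=k_t$. Using $|k|e^{-ct|k|^2}\le Ct^{-1/2}$, and the fact that $\hat G(m)=0$
for $|m|>2$, we find
\[
\int_{|k|>\eta}\jk\,|\widehat{T_*\Div G}|\,dk
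\le C\int\frac{|\hat G(m)|}{\eta+|m|}\,dm
\le C\|a\|_Z\|a'\|_X\sup_{|l|\le1}\int_{|n|\le1}\frac{w(n)\,dn}{\eta+|n+l|}.
\]
In the last integral, the set $|n|\le\eta$ contributes at most $C$, by
\eqref{vol}. On the remaining set $w\le2|n|^{-2}$, and H\"older's inequality
with exponents $3/2$ and $3$ gives the bound $C|\log\eta|$. This proves
\eqref{ZX}. The order of the factors played no role.

Now take $a=u'-u''$. Then $\|a\|_X\le C|\xi|$ and, by \eqref{TT},
$\|a\|_Z\le C|\xi|\eta|\log\eta|$. The field to be estimated is the restriction
of
\[
(T-T_*)\Div(u'\otimes u')+T_*\Div(a\otimes u'+u''\otimes a),
\]
so the lemma follows from \eqref{TT} and \eqref{ZX}.
\end{proof}

Let $F_0:=-\ell(b)$, with $b$ as in \eqref{b}. This is the force given by the
Stokes approximation of \eqref{NS}. We can now prove our main result on the
force.

\begin{theorem}\label{th:force}
Let $v$ be the solution of Theorem \ref{th:ex}, with $\varepsilon_0$ decreased
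if necessary, and set $\gamma:=|\omega|+\eta^2\log^2\eta$.

{\rm(i)} For every body,
\begin{equation}\label{F1}
F=F_0+KM(\xi,S)F_0+\mathcal Q(\xi)+O(\delta\gamma).
\end{equation}
Here $\mathcal Q$ is a homogeneous quadratic polynomial, whose coefficients
depend only on $\B$ and $S$ and are bounded uniformly in $S$. In particular,
\begin{equation}\label{F2}
F=F_0+\sqrt S\,KM(0,1)F_0+O\big(\delta(|\xi|+|\omega|+S\log^2S)\big).
\end{equation}

{\rm(ii)} If $\B=-\B$, $\xi=Ue_1$ and $|\omega|\le\sqrt S$, then
\begin{equation}\label{F3}
F=K\xi+KM(\xi,S)K\xi+O(|U|\gamma).
\end{equation}

{\rm(iii)} If, in addition, $\B$ is the unit ball, then
\begin{equation}\label{F4}
F_2=\frac9\pi\,U\sqrt S\,J_3(U/\sqrt S)+O(|U|\gamma).
\end{equation}
Hence $F_2/(U\sqrt S)\to\frac9\pi J_3(\lambda)$ whenever $S\to0$,
$\omega/\sqrt S\to0$ and $U/\sqrt S\to\lambda\in\R$, with $U\ne0$. For
$\lambda=0$ the limit is positive.
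\end{theorem}

\begin{proof}
(i) We allow $\xi$ to be as in \eqref{cx}, and in that case we define $F$ by
\eqref{Fl}. Since $\delta\le\eta+|\omega|$, we have
$S+|\omega|+\delta\eta+\delta^2\le C\gamma$. From \eqref{fix} and Lemma
\ref{lem:exp} we get, in $\cW$,
\begin{equation}\label{beta}
\beta=b+M\ell(\beta)-D_\xi\Lambda\beta+\cR T\Div(u\otimes u)+O(\delta\gamma).
\end{equation}
Also, $\cR T\Lambda=I+O(\eta)$ gives $\beta=b+O(\delta\eta+\delta^2)$. Thus
$\|\beta+\xi\|_\cW\le C\gamma$ and, by \eqref{fix}, $\|u+u'\|_X\le C\gamma$. Up
to errors $O(\delta\gamma)$, we may therefore make three replacements in
\eqref{beta}: $M\ell(\beta)$ by $M\ell(b)$, then $D_\xi\Lambda\beta$ by
$-D_\xi\Lambda\xi$, and $u\otimes u$ by $u'\otimes u'$. Lemma \ref{lem:Q} now
yields
\[
\beta=b+M\ell(b)+\big\{D_\xi\Lambda\xi+\cR T_*\Div(u''\otimes u'')\big\}
+O(\delta\gamma).
\]
The expression in braces is quadratic in $\xi$, with bounded coefficients.
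Applying $-\ell$ we obtain \eqref{F1}. Formula \eqref{F2} follows from Lemma
\ref{lem:M}(i) and the inequality $\eta^2\log^2\eta\le C(|\xi|+S\log^2S)$.

(ii) The map $u(x)\mapsto-u(-x)$ is an isometry of $X$. It takes a solution
with data $(\xi,S,\omega)$ to one with data $(-\xi,S,\omega)$, and it reverses
the force. By uniqueness, $F$ is odd in $\xi$. The same is true of $F_0$, which
is affine in $\xi$, so that $F_0=K\xi$. Fix $S$ and $\omega$, and set
\[
\Phi(U):=F-K\xi-KM(\xi,S)K\xi,\qquad \xi=Ue_1 .
\]
Since $\Phi$ is odd and $\mathcal Q$ is even, \eqref{F1} at $U$ and at $-U$
gives $|\Phi(U)|\le C\delta\gamma$. If $|U|\ge r:=S+|\omega|$, then
$\delta\le2|U|$ and \eqref{F3} follows.

For $|U|<r$ we use complex values of $U$. As $r\le2\sqrt S$, the disc $|U|<r$
satisfies \eqref{cx}. On this disc $\delta\le2r$, so the construction of
Theorem \ref{th:ex} applies once $\varepsilon_0$ is halved. By \eqref{A},
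$|\partial_U^jE|\le CS^{-j/2}\cE$ for $j=1,2$. Hence $T:Y\to X$ depends
holomorphically on $U$, and so does $(\cR T\Lambda)^{-1}$. The iterates
$\Psi^n(0)$ converge uniformly in $U$, and so does the limit in \eqref{M}. Thus
$\Phi$ is holomorphic on the disc. There $\sqrt S\le\eta\le3\sqrt S$, so that
$\gamma$ is comparable with $\gamma_0:=|\omega|+S\log^2S$, and
$|\Phi|\le Cr\gamma_0$. Since $\Phi(0)=0$, the Schwarz lemma gives
$|\Phi(U)|\le C|U|\gamma_0$. This proves \eqref{F3}.

(iii) The entry $(\Gamma_0)_{21}$ is odd in $k_2$. Hence \eqref{M} and
\eqref{G21} give $M_{21}=\sqrt S\,J_3(U/\sqrt S)/(4\pi^3)$. It remains to
insert $K=6\pi I$ in \eqref{F3} and to use Lemma \ref{lem:M}(ii).
\end{proof}

Formula \eqref{F2} is the law of Harper and Chang, and \eqref{F4} is that of
Saffman, Asmolov and McLaughlin. Indeed, $M$ is defined by the same point-force
problem that those authors solve. Their numerical evaluation gives
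$J_3(0)\simeq2.255$, that is, $\frac9\pi J_3(0)\simeq6.46$; our proofs do not
use this value. Since $J_3(0)>0$, Theorem \ref{th:D} applies to the ball
whenever $U\ne0$ and $S$, $U/\sqrt S$, $\omega/\sqrt S$ are small enough.

\section{The Plane Problem}
Let now $d=2$, $|\xi|\le\sqrt S$ and $L:=|\log S|$. Lemmas
\ref{lem:EN}--\ref{lem:G} remain available, with $w=\sigma$. We give $\cW$ the
additional norm
\[
\|b\|_*:=\|\nabla b\|_{L^2(\Omega_0)}+L^{-1}\|b\|_{L^2(\Omega_0)} .
\]

\begin{lemma}\label{lem:2b}
We have $\sigma\in L^s(\R^2)$ for $1<s<3/2$. Moreover, for $u,u'\in X$,
\[
\|\cR u\|_*\le C\|u\|_X,\qquad
\|\Div(u\otimes u')\|_Y\le CS^{-1/2}\|u\|_X\|u'\|_X .
\]
\end{lemma}

\begin{proof}
Suppose first that $S=1$. Then $\sigma\le|k|^{-2}$ and
$\sigma\le|k_1|^{-1/3}|k|^{-1}$. The second bound gives
$\int\sigma^sdk_2\le C_s|k_1|^{1-4s/3}$, and the first claim follows. Also
$\rho^{-1}\in L^{7/2}(\R^2)$, because $|\Sigma_R|\le4\min\{R^2,R^4\}$. For
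general $S$, the inequality $|k|\le|l|+|k-l|$ and scaling now give
\begin{gather*}
|k|\,(\sigma*\sigma)\le2\|\rho^{-1}\|_{7/2}\|\sigma\|_{7/5}=CS^{-1/2},\\
\int_{|k|\le1}\sigma\le CL,\qquad \int_{|k|\le1}|k|\sigma\le C .
\end{gather*}
The last two bounds yield the estimate of $\cR u$. Let $\|u\|_X=\|u'\|_X=1$,
and split $u\otimes u'=G+G'$ as in Lemma \ref{lem:bil}. The first bound gives
$\|\Div G\|_Y\le CS^{-1/2}$. The term $G'$ is treated as in that lemma. Each of
its summands has at most one low-frequency factor, whose transform now has
$L^1$ norm at most $CL$. Hence $\|\Div G'\|_Y\le CL\le CS^{-1/2}$.
\end{proof}

Because of the Stokes paradox, \eqref{Lam} must be modified. For $\mu\in\cM$,
and with $m$ as in the proof of Lemma \ref{lem:exp}, we now define
\[
(2\pi)^2T_0\mu:=\int_{|k|\le1}\Gamma_0m\,dk
+\int_{|k|>1}e^{ik\cdot x}\Gamma_0\hat\mu\,dk .
\]
Let $g\in\cW$, and let $\mathsf h$ be the associated Stokes flow. Since
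$\widehat{\Lambda g}/|k|\in L^2(\R^2)$, we have $\widehat{\Lambda g}(0)=0$, and
$\nabla T_0\Lambda g=\nabla\mathsf h$. Thus
\[
\cR T_0\Lambda g=g-g^\infty
\]
for a constant vector $g^\infty$. The map $g\mapsto g^\infty$ is bounded and
linear. It is the identity on constants, because $\Lambda$ annihilates them.

Fix $\varphi\in C_0^\infty(\Omega_0)$ with integral 1. For a constant vector
$a$, set
\[
\mu_a:=\varphi a-\Lambda\cR T_0(\varphi a),\qquad
Ba:=\big(\cR T_0(\varphi a)\big)^\infty .
\]
Then $\hat\mu_a(0)=a$ and $\cR T_0\mu_a=Ba$. Finally, define
\[
M:=\frac1{(2\pi)^2}\int_{\R^2}\big(1_{\{|k|>\sqrt S\}}\Gamma_0-\Gamma\big)dk,
\qquad \mathbb A:=\frac L{8\pi}I+B-M .
\]
By Lemma \ref{lem:G}, $|\Gamma|\le C\sigma$ everywhere, and
$|\Gamma-\Gamma_0|\le C\sqrt S|k|^{-3}$ for $|k|\ge2\sqrt S$. Hence $|M|\le C$,
and $|\mathbb A^{-1}|\le C/L$ for small $S$. By scaling, $M$ depends only on
$\xi/\sqrt S$.

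\begin{lemma}\label{lem:2l}
Let $S$ be sufficiently small, $f\in Y$ and $b\in\cW$. Then exactly one
$u\in X$ satisfies $\cR u=b$ and solves \eqref{lin} in $\Omega$ for some
$\mathsf p$. It has the form $u=T(\mu+f)$ with $\mu\in\cM$, and
\[
\|u\|_X\le C(\|b\|_*+\|f\|_Y),\qquad
\hat\mu(0)=\mathbb A^{-1}b^\infty+O\big(\sqrt S\|b\|_*+\|f\|_Y\big).
\]
\end{lemma}

\begin{proof}
For $\mu\in\cM$, and $y$ as in Lemma \ref{lem:G},
\[
(2\pi)^2(T\mu-T_0\mu-y)=\int_{|k|\le1}\Gamma\hat\mu(0)\,dk
+\int_{|k|\le1}(\Gamma-\Gamma_0)m\,dk
+\int_{|k|>1}e^{ik\cdot x}(\Gamma-\Gamma_0)\hat\mu\,dk .
\]
The integral of $\Gamma_0$ over $\sqrt S<|k|\le1$ equals $\frac\pi2LI$. The
above bounds on $\Gamma$ therefore give, in $\cW$,
\begin{equation}\label{exp2}
\cR T\mu=\cR T_0\mu+\Big(\frac L{8\pi}I-M\Big)\hat\mu(0)
+O\big(\sqrt SL\|\mu\|_\cM\big).
\end{equation}
Given $g\in\cW$, we look for a solution of $\cR T\mu=g$ of the form
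$\mu=\Lambda\beta+\mu_a$, with $\beta^\infty=0$. By \eqref{exp2}, the equation
reads $\beta+\mathbb Aa+\mathcal K(\beta,a)=g$, where $\mathcal K$ is linear
and has norm $O(\sqrt SL)$. Equivalently,
\[
\beta=\tilde g-\tilde g^\infty,\qquad a=\mathbb A^{-1}\tilde g^\infty,\qquad
\tilde g:=g-\mathcal K(\beta,a).
\]
For small $S$ this system has a unique solution, by contraction. The Poincar\'e
inequality gives $\|g-g^\infty\|_\cW\le C\|g\|_*$, and so
\[
\|\beta\|_\cW+|a|\le C\|g\|_*,\qquad
a=\mathbb A^{-1}g^\infty+O(\sqrt S\|g\|_*).
\]
We choose $g=b-\cR Tf$. Existence and both estimates then follow from Lemmas
\ref{lem:T} and \ref{lem:2b}.

As in Theorem \ref{th:lin}, a solution with $f=0$ and $b=0$ has the form
$u=T\mu$ with $\mu\in\cM$. Put $a=\hat\mu(0)$ and $\mu'=\mu-\mu_a$. Since
$\widehat{\mu'}(0)=0$, the field $T_0\mu'$ is a Stokes flow in $\Omega$ in the
class of Lemma \ref{lem:St}. With $\beta=\cR T_0\mu'$, the uniqueness in that
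lemma gives $P\widehat{\mu'}=P\widehat{\Lambda\beta}$. Hence
$T_0\Lambda\beta=T_0\mu'$, which means that $\beta^\infty=0$. Thus
$u=T(\Lambda\beta+\mu_a)$, and $(\beta,a)$ solves the above system with $g=0$.
We conclude that $u=0$.
\end{proof}

\begin{theorem}\label{th:2d}
Let $d=2$. There are $\varepsilon_0,\varepsilon_1>0$, depending only on $\B$,
such that the following holds if
\[
S\le\varepsilon_0,\qquad |\xi|\le\sqrt S,\qquad
|\omega|\le\varepsilon_0\sqrt S .
\]
Problem \eqref{NS} has exactly one solution $v=V+u$ with
$\|u\|_X\le\varepsilon_1\sqrt S$. It is smooth in $\Omega$, it attains the
limit in \eqref{NS} uniformly, and $u\in L^r$ outside a large ball for all
$r>3$. With $\delta_*:=|\xi|/L+S+|\omega|$, we have $\|u\|_X\le C\delta_*$ and
\begin{equation}\label{F5}
F=\mathbb A^{-1}\big(\xi+(Sx_2e_1-\omega\times x)^\infty\big)
+O(\delta_*^2/\sqrt S).
\end{equation}
In particular, for the unit disc and $\xi=Ue_1$,
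\begin{equation}\label{F6}
F_1=\frac{8\pi U}L+O\Big(\frac{|U|}{L^2}+\frac{\delta_*^2}{\sqrt S}\Big),\qquad
F_2=\frac{32\,U}{L^2}J_2\Big(\frac U{\sqrt S}\Big)
+O\Big(\frac{|U|}{L^3}+\frac{\delta_*^2}{\sqrt S}\Big).
\end{equation}
\end{theorem}

\begin{proof}
The field \eqref{b} satisfies $\|b\|_*\le C\delta_*$. Define $\Psi$ as in
Theorem \ref{th:ex}, now by means of Lemma \ref{lem:2l}. By Lemma \ref{lem:2b},
\begin{gather*}
\|\Psi(u)\|_X\le C_0\big(\delta_*+S^{-1/2}\|u\|_X^2\big),\\
\|\Psi(u)-\Psi(u')\|_X\le C_0S^{-1/2}(\|u\|_X+\|u'\|_X)\|u-u'\|_X .
\end{gather*}
Take $\varepsilon_1=1/(4C_0)$. The ratio
$\delta_*/\sqrt S\le L^{-1}+\sqrt S+\varepsilon_0$ is small with
$\varepsilon_0$. Hence $\Psi$ is a contraction of the ball of radius
$\varepsilon_1\sqrt S$, and its fixed point satisfies
$\|u\|_X\le2C_0\delta_*$.

The embeddings used in the last part of the proof of Theorem \ref{th:ex} also
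hold in the plane. That argument gives smoothness, uniform decay and, by the
summability of $\sigma$, the property $u\in L^r$ for $r>3$. As in \eqref{Fl},
$F=-\hat\mu(0)$. Since $\sqrt S\delta_*\le\delta_*^2/\sqrt S$, formula
\eqref{F5} follows from Lemma \ref{lem:2l}.

For the disc we choose $\varphi$ radial. Then $B$ commutes with all orthogonal
maps, so it is a multiple of $I$. Also, $g^\infty=0$ for every odd field $g$,
because $T_0\Lambda g$ is then odd. Finally,
\[
(\mathbb A^{-1})_{11}=\frac{8\pi}L+O(L^{-2}),\qquad
(\mathbb A^{-1})_{21}=\Big(\frac{8\pi}L\Big)^2M_{21}+O(L^{-3}),
\]
and $M_{21}=J_2(U/\sqrt S)/(2\pi^2)$ by \eqref{G21}. This proves \eqref{F6}.
\end{proof}

For example, if $\omega=O(S)$ and $S\le|U|=o(\sqrt S)$, then
$F_2\log^2S/U\to32J_2(0)>0$ as $S\to0$. The cylinder thus experiences a
transverse force that does not depend on its spin at leading order, as
Bretherton predicted.

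\begin{thebibliography}{99}\small
\bibitem{As} E.S. Asmolov, Dynamics of a spherical particle in a laminar
boundary layer, \emph{Fluid Dyn.} 25 (1990), 886--890.
\bibitem{AF} E.S. Asmolov and F. Feuillebois, Far-field disturbance flow
induced by a small non-neutrally buoyant sphere in a linear shear flow,
\emph{J. Fluid Mech.} 643 (2010), 449--470.
\bibitem{Br} F.P. Bretherton, Slow viscous motion round a cylinder in a simple
shear, \emph{J. Fluid Mech.} 12 (1962), 591--613.
\bibitem{CGH} M. Campiti, G.P. Galdi and M. Hieber, Global existence of strong
solutions for 2-dimensional Navier--Stokes equations on exterior domains with
growing data at infinity, \emph{Commun. Pure Appl. Anal.} 13 (2014),
1613--1627.
\bibitem{CMM} F. Candelier, B. Mehlig and J. Magnaudet, Time-dependent lift and
drag on a rigid body in a viscous steady linear flow, \emph{J. Fluid Mech.} 864
(2019), 554--595.
\bibitem{CK} M. Cannone and G. Karch, Smooth or singular solutions to the
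Navier--Stokes system?, \emph{J. Differential Equations} 197 (2004), 247--274.
\bibitem{EP} T. Ellingsen and E. Palm, Stability of linear flow, \emph{Phys.
Fluids} 18 (1975), 487--488.
\bibitem{FS} R. Finn and D.R. Smith, On the stationary solutions of the
Navier--Stokes equations in two dimensions, \emph{Arch. Rational Mech. Anal.}
25 (1967), 26--39.
\bibitem{FHW} T.M. Fischer, G.C. Hsiao and W.L. Wendland, Singular
perturbations for the exterior three-dimensional slow viscous flow problem,
\emph{J. Math. Anal. Appl.} 110 (1985), 583--603.
\bibitem{Gab} G.P. Galdi, \emph{An Introduction to the Mathematical Theory of
the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.
\bibitem{Ga} G.P. Galdi, Existence, uniqueness and asymptotic behavior of
regular time-periodic viscous flow around a moving body: rotational case, arXiv
preprint, June 2020.
\bibitem{GGKRS} G.P. Galdi, F. Gazzola, M.V. Korobkov, X. Ren and G. Sperone,
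On the uniqueness and structural stability of Couette--Poiseuille flow in a
channel for arbitrary values of the flux, arXiv:2602.16460.
\bibitem{HC} E.Y. Harper and I-D. Chang, Maximum dissipation resulting from
lift in a slow viscous shear flow, \emph{J. Fluid Mech.} 33 (1968), 209--225.
\bibitem{HS} M. Hieber and O. Sawada, The Navier--Stokes equations in $\R^n$
with linearly growing initial data, \emph{Arch. Ration. Mech. Anal.} 175
(2005), 269--285.
\bibitem{Ke} Lord Kelvin (W. Thomson), Stability of fluid motion: rectilineal
motion of viscous fluid between two parallel planes, \emph{Phil. Mag.} 24
(1887), 188--196.
\bibitem{LS} Y. Le Jan and A.S. Sznitman, Stochastic cascades and 3-dimensional
Navier--Stokes equations, \emph{Probab. Theory Related Fields} 109 (1997),
343--366.
\bibitem{Le} J. Leray, \'Etude de diverses \'equations int\'egrales non
lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, \emph{J.
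Math. Pures Appl.} 12 (1933), 1--82.
\bibitem{McL} J.B. McLaughlin, Inertial migration of a small sphere in linear
shear flows, \emph{J. Fluid Mech.} 224 (1991), 261--274.
\bibitem{MBB} K. Miyazaki, D. Bedeaux and J. Bonet Avalos, Drag on a sphere in
slow shear flow, \emph{J. Fluid Mech.} 296 (1995), 373--390.
\bibitem{Sa} P.G. Saffman, The lift on a small sphere in a slow shear flow,
\emph{J. Fluid Mech.} 22 (1965), 385--400; Corrigendum, 31 (1968), 624.
\bibitem{St} H.A. Stone, Philip Saffman and viscous flow theory, \emph{J. Fluid
Mech.} 409 (2000), 165--183.
\bibitem{Wa} W. Wang, Stability of the Couette flow under the 2D steady
Navier--Stokes flow, arXiv:1905.08014.
\end{thebibliography}
\end{document}
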